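# Doubly exponential lower bounds in the Hales–Jewett theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-colour Hales–Jewett number satisfies $\mathrm{HJ}(m,2)\ge 2^{2^{cm^{2/3}/\log m}}$. The best previous lower bound was $2^{cm\log m}$. For a fixed alphabet size $m$ we prove $\mathrm{HJ}(m,r)\ge 2^{c_m(\log r)^{m-1}}$, replacing the exponent $\lceil\log_2 m\rceil$ that comes from Rankin's 1961 construction. This also gives larger corner-free sets in every dimension at least three. Similar bounds hold for the number of intervals in the wildcard set of a monochromatic line, which answers a question of Conlon and Kamčev.

## 1. Introduction

A *combinatorial line* in $[m]^n$ is a set of $m$ words $w^1,\dots,w^m$ that agree outside a non-empty *wildcard set* $S\subseteq[n]$, where $w^i$ is identically $i$ on $S$. Hales and Jewett [10] proved that if $n$ is large enough, then every $r$-colouring of $[m]^n$ has a monochromatic line. Let $\mathrm{HJ}(m,r)$ be the least such $n$. Shelah [20] gave a primitive recursive upper bound. This paper concerns lower bounds. Logarithms are to base 2 unless written $\ln$.

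### Previous results

The strongest asymptotic lower bounds have come from arithmetic progressions, through the inequality $\mathrm{HJ}(m,r)\ge (W(m,r)-1)/(m-1)$, where $W(m,r)$ is the van der Waerden number.

**A fixed number of colours.** For decades the lower bounds were exponential in $m$; see Berlekamp [3] and Campos, Fox and Schildkraut [4]. Fox and Hunter [7] obtained superexponential growth for three colours. A recent preprint of OpenAI [17] gives $W(m,r)>m^{cm\lfloor\log r\rfloor}$ for large $m$, and hence
$$\mathrm{HJ}(m,2)\ge 2^{cm\log m}.$$
To our knowledge this is the best previous bound. For small parameters, see Mouhib [16].

**A fixed alphabet.** The constructions of Behrend [2] and Rankin [19] give
$$\mathrm{HJ}(m,r)\ge 2^{c_m(\log r)^{\lceil \log m\rceil}}.$$
The same exponent $\lceil\log m\rceil$ governs the best known line-free sets [18], corner-free sets, and protocols for the Exactly-$N$ problem [5]. Linial and Shraibman [15], Green [8], and Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman [11] improved the constants, but not this exponent.

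**Intervals.** Let $\mathcal I(m,r)$ be the least $q$ such that, for all large $n$, every $r$-colouring of $[m]^n$ has a monochromatic line whose wildcard set is a union of at most $q$ intervals. Shelah's proof gives $\mathcal I(m,r)\le \mathrm{HJ}(m-1,r)$. Conlon and Kamčev [6] proved that $\mathcal I(3,r)=r$ for odd $r$. For even $r$ the value is $r-1$, by Leader and Räty [13] and Kamčev and Spiegel [12]. Conlon and Kamčev asked whether $\mathcal I(m,r)>cr$ for some $m\ge4$, $r\ge2$ and $c>1$.

### New results

**Theorem 1.** There is an absolute constant $c>0$ such that, for all sufficiently large $m$,
$$\mathrm{HJ}(m,2)\ \ge\ 2^{2^{cm^{2/3}/\log m}}\qquad\text{and}\qquad \mathrm{HJ}(m,2^m)\ \ge\ 2^{2^{cm}}.$$

**Theorem 2.** For each $m\ge3$ there is $c_m>0$ such that, for all sufficiently large $r$,
$$\mathrm{HJ}(m,r)\ \ge\ 2^{c_m(\log r)^{m-1}}.$$

The exponent in Theorem 2 exceeds Rankin's for every $m\ge4$.

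**Theorem 3.** Both bounds of Theorem 1 hold with $\mathcal I$ in place of $\mathrm{HJ}$, after decreasing $c$. Moreover, for each $m\ge4$ there is $c_m>0$ such that $\mathcal I(m,r)\ge 2^{c_m(\log r)^{m-2}}$ for all sufficiently large $r$.

So the answer to the question of Conlon and Kamčev is yes. Already $\mathcal I(4,r)$ grows faster than every polynomial in $r$.

In the *Exactly-$N$ problem*, $m$ players must decide whether $y_1+\dots+y_m=N$, where $y_i\in[N]$. Player $i$ sees every input except $y_i$, and the players communicate by broadcast.

**Corollary 4.** Fix $m\ge3$. There is a constant $C_m$ such that the following hold for $N,n\ge2$.

1. Some subset of $[N]^{m-1}$ of density at least $2^{-C_m(\log N)^{1/(m-1)}}$ contains no set $\{x,x+de_1,\dots,x+de_{m-1}\}$ with $d\ne0$.
2. Some subset of $[m]^n$ of density at least $2^{-C_m(\log n)^{1/(m-1)}}$ contains no combinatorial line.
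3. Exactly-$N$ with $m$ players has a deterministic protocol using at most $C_m(\log N)^{1/(m-1)}$ bits.

Also, for a suitable absolute constant $C$, Exactly-$N$ with $\lceil C\log\log N\rceil$ players has a deterministic protocol using $O(\log\log N)$ bits.

### Method

Section 2 reduces everything to colouring $\mathbb Z^m$ without monochromatic corners. Section 3 proves Theorem 2 by an induction that uses one extra letter per step, whereas Rankin's argument doubles the number of letters at each step.

The two-colour bound has three ingredients.

- In Section 4 we replace Behrend's convex function by a function of $k$ variables that is *subharmonic* outside an exponentially small set. This lets us test exponentially many conditions on the common difference at once. Avoiding an exponentially rare column pattern is the idea behind Grolmusz's protocol [9]; see [1] for related constructions in $\mathbb F_2^n$.
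- In Section 5 we choose these conditions adaptively, using the identity behind Section 3.
- In Section 6 we reduce the number of colours to two by random projections.

The only outside result used in the constructions is Hoeffding's inequality.

## 2. Corners

Let $P$ be a finite set. A *corner* in $\mathbb Z^P$ with *difference* $d$ is a family $(y+de_p)_{p\in P}$, where $y\in\mathbb Z^P$, $d\in\mathbb Z$, and the $e_p$ are the standard basis vectors. A colouring of $\mathbb Z^P$ is *$N$-free* if no corner with $1\le|d|\le N$ is monochromatic. Let $G(m,r)$ be the largest $N$ for which $\mathbb Z^m$ has an $N$-free $r$-colouring.

A map $\pi:P'\to P$ induces a linear map $\pi_*:\mathbb Z^{P'}\to\mathbb Z^P$ with $\pi_*e_i=e_{\pi(i)}$. It satisfies
$$\pi_*(y+de_i)=\pi_*y+de_{\pi(i)}.\tag{1}$$
Taking $\pi$ surjective shows that $G(m,r)$ is non-decreasing in $m$.

The first inequality below is standard. The other two count changes of letter, as Conlon and Kamčev [6] do.

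**Lemma 5.** For $m\ge 3$ we have $\mathrm{HJ}(m,r)>G(m,r)$. For $m\ge4$ we also have
$$\mathcal I(m,r^m)>G(m-1,r),\qquad \mathcal I(m,r)>G(\lfloor m/2\rfloor,r).$$

*Proof.* The vectors of letter counts along a line with wildcard set $S$ form a corner with difference $|S|\in[n]$. Colouring each word by the colour of its count vector gives the first inequality.

For a word $w\in[m]^n$, put $w_0=1$. For $A\subseteq[m]$, define $v^A(w)\in\mathbb Z^A$ by
$$v^A(w)_i=\#\{t\in[n]: w_t=i,\ w_{t-1}\notin A\}.$$
Consider a line $w^1,\dots,w^m$ whose wildcard set has $q$ maximal intervals. As $i$ ranges over $A$, the set of positions at which $w^i$ has a letter of $A$ does not change. Therefore $(v^A(w^i))_{i\in A}$ is a corner. Its difference $q_A$ is the number of maximal wildcard intervals preceded by a letter outside $A$. Let $a$ be the letter preceding the first wildcard interval. Then $1\le q_A\le q$ whenever $a\notin A$.

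For the second inequality, let $N=G(m-1,r)$. Colour $w$ by the colours of $v^A(w)$ under an $N$-free $r$-colouring, for all $m$ sets $A$ of size $m-1$. If $q\le N$, the set $A=[m]\setminus\{a\}$ shows that the line is not monochromatic.

For the third inequality, let $N=G(\lfloor m/2\rfloor,r)$. Partition $[m]$ into sets $A_0,A_1$ of size at least $\lfloor m/2\rfloor$, and take $N$-free colourings $\chi_j:\mathbb Z^{A_j}\to\mathbb Z/r\mathbb Z$. Colour $w$ by
$$\chi_0(v^{A_0}(w))+\chi_1(v^{A_1}(w)).$$
Suppose $q\le N$ and, say, $a\notin A_0$. On the words $w^i$ with $i\in A_0$, the first summand is non-constant and the second is constant. So the line is not monochromatic. ∎

## 3. Fixed alphabets

**Proposition 6.** For every $m\ge2$ there is $C_m$ such that, for all $N\ge2$, there is an $N$-free colouring of $\mathbb Z^m$ with at most $2^{C_m(\log N)^{1/(m-1)}}$ colours.

*Proof.* For $m=2$, colour $x$ by $x_1 \bmod (N+1)$. Now let $m\ge3$ and put
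$$L=\lceil(\log N)^{1/(m-1)}\rceil,\qquad q=\lceil (N+1)^{1/L}\rceil,\qquad N'=mLq^2.$$
Then $\log N'=O_m\big((\log N)^{(m-2)/(m-1)}\big)$. By induction, $\mathbb Z^{m-1}$ has an $N'$-free colouring $\chi'$ with $2^{O_m((\log N)^{1/(m-1)})}$ colours.

For $t\in\mathbb Z$, let $v(t)\in\{0,\dots,q-1\}^L$ be the vector of base-$q$ digits of $t \bmod q^L$. For $x\in\mathbb Z^m$ and $a\in[m]$, define
$$S(x)=\sum_{i=1}^m v(x_i),\qquad z^a(x)=\Big(\big\langle S(x)-m\,v(x_a),\ v(x_i)\big\rangle\Big)_{i\ne a}\in\mathbb Z^{m-1}.$$
The colour of $x$ records the numbers $\lfloor S(x)_j/q\rfloor\in\{0,\dots,m-1\}$ for $0\le j<L$, together with the colours $\chi'(z^a(x))$ for $a\in[m]$. The first part plays the role of the carry vector in [14]. The number of colours is as claimed.

Suppose the corner $x^i=y+de_i$ is monochromatic, where $1\le|d|\le N$. All the $x^i$ have the same coordinate sum, so $\sum_jS(x^i)_jq^j \bmod q^L$ is independent of $i$. The quotients $\lfloor S(x^i)_j/q\rfloor$ are also independent of $i$. By uniqueness of base-$q$ expansions, so are the remainders $S(x^i)_j\bmod q$. Thus all the $S(x^i)$ equal one vector $S$. It follows that, for every $i$,
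$$v(y_i+d)-v(y_i)=\delta,\qquad\text{where }\ \delta=S-\sum_a v(y_a).$$
We have $\delta\ne0$ because $0<|d|<q^L$.

Put $U_a=S-m\,v(y_a)$. Then $\sum_aU_a=m\delta$, so
$$\sum_a\langle U_a,\delta\rangle=m\langle\delta,\delta\rangle>0.$$
Choose $a$ with $\langle U_a,\delta\rangle\ne0$. For each $i\ne a$, the $a$th coordinate of $x^i$ is $y_a$, and hence
$$z^a(x^i)=\big(\langle U_a,v(y_j)\rangle\big)_{j\ne a}+\langle U_a,\delta\rangle e_i .$$
These $m-1$ points form a $\chi'$-monochromatic corner. Its difference is non-zero and has absolute value at most $L\cdot mq\cdot q=N'$. This is a contradiction. ∎

Proposition 6 gives $G(m,r)\ge2^{c_m(\log r)^{m-1}}$ for large $r$. By Lemma 5, Theorem 2 follows. Applying the second inequality of Lemma 5 with $\lfloor r^{1/m}\rfloor$ in place of $r$ gives the last statement of Theorem 3.

## 4. A subharmonic test

Write $\mathbb T=\mathbb R/\mathbb Z$. For $t\in\mathbb T$, let $\|t\|$ be its distance from $0$ and let $\{t\}$ be its representative in $[0,1)$. In Sections 4–6, $k$ is a sufficiently large integer and
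$$M=\lfloor2^{k/400}\rfloor.$$

**Lemma 7.** For every set $\Gamma\subset\mathbb T$ with $|\Gamma|\le M$, there is a map $F_\Gamma:\mathbb Z^k\to[2^{6k}]$ with the following property. Let $X\in\mathbb Z^k$ and $d\in\mathbb Z$, and suppose that
$$F_\Gamma(X+de_i)=F_\Gamma(X-de_i)=F_\Gamma(X)$$
for at least $0.95k$ indices $i$. Then $\|\gamma d\|\le2^{-k}$ for every $\gamma\in\Gamma$.

*Proof.* Define two functions on $\mathbb T$ by
$$g(t)=2+\cos2\pi t,\qquad \psi(t)=\frac2{g(t)}-1.$$
Then $1\le g\le3$, $-\frac13\le\psi\le1$, $|\psi'|\le4\pi$, and
$$\int_{\mathbb T}\psi=\frac2{\sqrt3}-1>0.15.$$
Since $g(t)\psi(t)=-\cos 2\pi t$, we have the exact identity
$$g(t+\delta)+g(t-\delta)-2g(t)=4\sin^2(\pi\delta)\,g(t)\psi(t).\tag{2}$$

*Step 1: a small family of shifts.* Call an array $\theta\in\mathbb T^{k\times M}$ *good* if $\sum_{i=1}^k\psi(\theta_{ij})\ge0.09k$ for every $j\in[M]$. We claim that there are arrays $\omega^1,\dots,\omega^{10kM}$ such that, for every array $\theta$, at least one of the arrays $\theta+\omega^s$ is good.

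Fix $\theta$ and choose $\omega$ uniformly at random. For each $j$, Hoeffding's inequality gives
$$\Pr\Big(\sum_i\psi(\theta_{ij}+\omega_{ij})<0.1k\Big)\le\exp\Big(-\frac{2(0.05)^2k}{(4/3)^2}\Big)\le e^{-k/400}.$$
As $Me^{-k/400}\le\frac12$, all $M$ of these sums are at least $0.1k$ with probability at least $\frac12$.

There are $1000^{kM}<2^{10kM}$ arrays whose entries are multiples of $1/1000$. Choose $10kM$ shifts independently. By a union bound, with positive probability each of these arrays has a shift making all $M$ sums at least $0.1k$. Rounding an arbitrary array to multiples of $1/1000$ changes each sum by at most $4\pi k/2000<0.01k$. This proves the claim.

*Step 2: the map.* List the elements of $\Gamma$ as $\gamma_1,\dots,\gamma_M$, padding with zeros if necessary. For $X\in\mathbb Z^k$, let $s(X)$ be the least $s$ for which the array $(\gamma_jX_i+\omega^s_{ij})$ is good. Put
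$$Q_s(X)=\sum_{j=1}^M\prod_{i=1}^k g(\gamma_jX_i+\omega^s_{ij}),\qquad F_\Gamma(X)=\Big(s(X),\ \big\lfloor16^kQ_{s(X)}(X)\big\rfloor\Big).$$
Since $1\le Q_s\le M3^k$, there are at most $10kM^2\,48^k\le2^{6k}$ possible values. We identify them with elements of $[2^{6k}]$.

*Step 3: the test.* Let $I$ be the set of indices in the hypothesis. Put $s=s(X)$ and $\theta_{ij}=\gamma_jX_i+\omega^s_{ij}$. The array $\theta$ is good and $\psi\le1$, so $\sum_{i\in I}\psi(\theta_{ij})\ge0.04k$ for every $j$. Using (2), $g\ge1$ and $\sin^2(\pi t)\ge4\|t\|^2$, we obtain
$$
\begin{aligned}
\sum_{i\in I}\big(Q_s(X+de_i)+Q_s(X-de_i)-2Q_s(X)\big)
&=\sum_{j=1}^M4\sin^2(\pi\gamma_jd)\Big(\prod_{i=1}^kg(\theta_{ij})\Big)\sum_{i\in I}\psi(\theta_{ij})\\
&\ge0.64k\sum_{j=1}^M\|\gamma_jd\|^2 .
\end{aligned}
$$
For $i\in I$, the hypothesis gives $s(X\pm de_i)=s$ and $|Q_s(X\pm de_i)-Q_s(X)|<16^{-k}$. So the left side is at most $2k\cdot16^{-k}$. Hence $\|\gamma_jd\|^2\le4\cdot16^{-k}\le4^{-k}$ for every $j$. ∎

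This already gives a doubly exponential bound.

**Proposition 8.** We have $G(2k+1,2^{6k})\ge2^M-1$. Consequently $G(m,2^m)\ge2^{2^{cm}}$ for an absolute constant $c>0$ and all large $m$.

*Proof.* Take $\Gamma=\{2^{-j}:1\le j\le M\}$. Index the coordinates of $\mathbb Z^{2k+1}$ by $-k,\dots,k$, and colour $x$ by $F_\Gamma\big((x_i-x_{-i})_{i\in[k]}\big)$.

Under the map $x\mapsto(x_i-x_{-i})_{i\in[k]}$, a corner with difference $d$ becomes a set $\{X\}\cup\{X\pm de_i:i\in[k]\}$. If $0<|d|<2^M$, then $\|2^{-j}d\|=\frac12$ for some $j\in[M]$. By Lemma 7, the corner is not monochromatic. For the last statement, take $k=\lfloor m/6\rfloor$. ∎

## 5. Choosing the frequencies adaptively

We call the elements of $\Gamma$ *frequencies*. The fixed set of frequencies in Proposition 8 detects differences up to $2^{2^{ck}}$. We now reach $2^{2^{ck^2/\log k}}$ with no more frequencies, by letting them depend on the point. Put
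$$h=\Big\lfloor\frac k{4000\log k}\Big\rfloor,\qquad B=2h,\qquad L=\lfloor2^{k/1000}\rfloor,\qquad N=2^{L^h-1}.\tag{3}$$

**Lemma 9.** One can assign to each $Y\in\mathbb Z^B$ a label $\sigma(Y)$, from a fixed set of size at most $2^{hk}$, and a set $\Gamma(Y)\subset\mathbb T$ of size at most $M$, so that the following holds.

Let $Y^b=y+de_b$, $b\in[B]$, be a corner with $1\le|d|\le N$. Suppose that $\sigma(Y^b)$ is the same for all $b$ in a set $W\subseteq[B]$ with $|W|\ge h$. Then $\|\gamma d\|>2^{-k}$ for some $b\in W$ and some $\gamma\in\Gamma(Y^b)$.

*Proof.* Let $q_t=2^{L^{h-t}}$ for $0\le t\le h$. Thus $q_t=q_{t+1}^L$, $q_0=2N$ and $q_h=2$. Let
$$R=2^{k-2},\qquad \mathcal K=\{2^{(7/5)^\nu}:\nu\in[k^2]\}\subset\mathbb R.$$

*Construction.* Set $\Lambda_0(Y)=\{1/q_0\}\subset\mathbb T$. For $t=0,\dots,h-1$, carry out the following three steps.

1. For $\beta\in\Lambda_t(Y)$ and $0\le j<L$, write $\beta_j=q_{t+1}^j\beta$. Let $\Gamma_t(Y)$ be the set of all these $\beta_j$.

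2. Let $\sigma_t(Y)$ be the least $\tau\in\{0,\frac1R,\dots,\frac{R-1}R\}$ such that
$$\|\gamma Y_a-\tau\|\ge\frac1{2R}\quad\text{for all }\gamma\in\Gamma_t(Y)\text{ and }a\in[B].\tag{4}$$

3. For $\beta\in\Lambda_t(Y)$, $a\in[B]$ and $0\le j<L$, define the real numbers
$$\theta^\beta_{aj}(Y)=\{\beta_jY_a-\sigma_t(Y)\},\qquad u^\beta_{aj}(Y)=\sum_{a'=1}^B\theta^\beta_{a'j}(Y)-B\,\theta^\beta_{aj}(Y).$$
Let $\Lambda_{t+1}(Y)$ consist of the frequencies
$$\sum_{j=0}^{L-1}\big\lfloor Ku^\beta_{aj}(Y)\big\rfloor\beta_j,\qquad\text{for }\beta\in\Lambda_t(Y),\ a\in[B],\ K\in\mathcal K.$$

We have $|\Lambda_t(Y)|\le(Bk^2)^t\le k^{3h}\le2^{3k/4000}$, and so $|\Gamma_t(Y)|\le2^{7k/4000}$. Each pair $(\gamma,a)$ rules out at most one value of $\tau$ in (4). Since $B|\Gamma_t(Y)|<R$, step 2 is always possible.

Define $\sigma(Y)=(\sigma_0(Y),\dots,\sigma_{h-1}(Y))$ and $\Gamma(Y)=\bigcup_{t<h}\Gamma_t(Y)$. There are at most $R^h\le 2^{hk}$ labels, and $|\Gamma(Y)|\le h2^{7k/4000}\le M$.

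*Verification.* Suppose for a contradiction that
$$\|\gamma d\|\le2^{-k}\quad\text{for all }b\in W\text{ and }\gamma\in\Gamma(Y^b).\tag{5}$$
We prove the following statement by induction on $t=0,\dots,h-1$.

> $(\mathrm S_t)$ There are a set $W_t\subseteq W$ with $|W_t|\ge h-t$ and a frequency $\beta\in\bigcap_{b\in W_t}\Lambda_t(Y^b)$ with $\|\beta d\|\ge1/q_t$.

Statement $(\mathrm S_0)$ holds with $W_0=W$ and $\beta=1/q_0$, because $1\le|d|\le q_0/2$.

Assume $(\mathrm S_t)$ and write $q=q_{t+1}$. Let $\delta_j\in[-\frac12,\frac12)$ represent $\beta_jd$, and put $\rho=(\sum_j\delta_j^2)^{1/2}$. Since $W_t$ is non-empty, (5) gives $|\delta_j|\le2^{-k}$ for all $j$.

If every $|\delta_j|$ were less than $1/(2q)$, we would have $\delta_{j+1}=q\delta_j$ for all $j<L-1$. Then $|\delta_{L-1}|\ge q^{L-1}/q_t=1/q$, which is a contradiction. Therefore
$$\frac1{2q}\le\rho\le\sqrt L\,2^{-k}\le2^{-k/2}.\tag{6}$$
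For $t=h-1$ we have $q=2$, and (6) is impossible. It therefore remains only to deduce $(\mathrm S_{t+1})$ when $t<h-1$.

By (6), $k/2\le\log(1/\rho)\le L^h\le 2^{k^2/1000}$. The logarithms of consecutive elements of $\mathcal K$ have ratio $7/5$, so there is $K\in\mathcal K$ with
$$\rho^{-5/4}\le K\le\rho^{-7/4}.\tag{7}$$

Let $\tau$ be the common value of $\sigma_t(Y^b)$ for $b\in W$, and put $\varphi_{aj}=\{\beta_jy_a-\tau\}$. Fix $b\in W_t$. By (4), the number $\theta^\beta_{bj}(Y^b)$ is at distance at least $1/(2R)=2^{1-k}>|\delta_j|$ from both $0$ and $1$. Subtracting $\delta_j$ therefore leaves it in $[0,1)$, and we get
$$\theta^\beta_{bj}(Y^b)=\varphi_{bj}+\delta_j,\qquad\theta^\beta_{aj}(Y^b)=\varphi_{aj}\quad(a\ne b).$$
For every $a\in[B]$, define
$$U_{aj}=\sum_{a'=1}^B\varphi_{a'j}+\delta_j-B\varphi_{aj},\qquad\xi_a=\sum_j\lfloor KU_{aj}\rfloor\beta_j.$$
For every $b\in W_t\setminus\{a\}$ we then have $u^\beta_{aj}(Y^b)=U_{aj}$, and so $\xi_a\in\Lambda_{t+1}(Y^b)$.

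As in Section 3, $\sum_aU_{aj}=B\delta_j$. The element $\sum_a\xi_ad\in\mathbb T$ is represented by the real number $z=\sum_{a,j}\lfloor KU_{aj}\rfloor\delta_j$, and
$$|z-BK\rho^2|\le B\sum_j|\delta_j|\le B\sqrt L\,\rho.$$
By (6) and (7), we have $K\rho\ge2^{k/8}\ge\sqrt L+2$ and $K\rho^2\le2^{-k/8}$. It follows that
$$2B\rho\le z\le2BK\rho^2\le\tfrac12.$$
Hence $\|\sum_a\xi_ad\|\ge2B\rho\ge B/q$, so $\|\xi_ad\|\ge1/q$ for some $a\in[B]$. This frequency $\xi_a$ and the set $W_{t+1}=W_t\setminus\{a\}$ establish $(\mathrm S_{t+1})$. ∎

## 6. Two colours

Keep the parameters (3), and let $P=[B]\times[k]\times\{-1,0,1\}$. Given a map $\Phi$ on $\mathbb Z^P$, a *pattern* of $\Phi$ is a function on $P$ of the form
$$p\mapsto\Phi(w+de_p),\qquad\text{where } w\in\mathbb Z^P\text{ and }1\le|d|\le N.$$
We first construct a colouring that has few patterns, all of them far from constant.

**Lemma 10.** There is a map $\Phi$ from $\mathbb Z^P$ to a finite set $\mathcal C$ such that:

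- (a) $\Phi$ has at most $2^{k^3/(100\log k)}$ patterns;
- (b) every pattern takes each value on at most $\frac{199}{200}|P|$ elements of $P$.

*Proof.* For $x\in\mathbb Z^P$, define $Y(x)\in\mathbb Z^B$ and $X^1(x),\dots,X^B(x)\in\mathbb Z^k$ by
$$Y(x)_b=\sum_{i,\varepsilon}x_{(b,i,\varepsilon)},\qquad X^b(x)_i=x_{(b,i,1)}-x_{(b,i,-1)}.$$
With the maps from Lemmas 7 and 9, put
$$\Phi(x)=\Big(\sigma(Y(x)),\ F_{\Gamma(Y(x))}(X^1(x)),\ \dots,\ F_{\Gamma(Y(x))}(X^B(x))\Big).$$

Consider a corner $x^p=w+de_p$ with $1\le|d|\le N$. Write $Y^b=Y(w)+de_b$ and $Z^a=X^a(w)$. For $p=(b,i,\varepsilon)$ we have
$$Y(x^p)=Y^b,\qquad X^b(x^p)=Z^b+\varepsilon de_i,\qquad X^a(x^p)=Z^a\quad(a\ne b).\tag{8}$$

(a) By (8), the pattern is determined by

- the $B$ labels $\sigma(Y^b)$,
- the $B^2$ values $F_{\Gamma(Y^b)}(Z^a)$, and
- the $2Bk$ values $F_{\Gamma(Y^b)}(Z^b\pm de_i)$.

So the logarithm of the number of patterns is at most
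$$Bhk+6k(B^2+2Bk)\le19Bk^2\le\frac{k^3}{100\log k}.$$

(b) Suppose the pattern is constant outside an exceptional set of at most $|P|/200=3Bk/200$ elements. Let $W$ be the set of $b\in[B]$ for which at most $k/20$ of the elements $(b,i,\varepsilon)$ are exceptional. Then $|W|\ge0.7B\ge h$, and $\sigma(Y^b)$ is the same for all $b\in W$.

Fix $b\in W$. For at least $0.95k$ indices $i$, none of the three elements $(b,i,\varepsilon)$ is exceptional. For these $i$, (8) gives
$$F_{\Gamma(Y^b)}(Z^b+de_i)=F_{\Gamma(Y^b)}(Z^b-de_i)=F_{\Gamma(Y^b)}(Z^b).$$
By Lemma 7, $\|\gamma d\|\le2^{-k}$ for every $\gamma\in\Gamma(Y^b)$. This holds for every $b\in W$, contradicting Lemma 9. ∎

**Proposition 11.** We have $G(20k^3,2)\ge N$. Consequently $G(m,2)\ge2^{2^{cm^{2/3}/\log m}}$ for an absolute constant $c>0$ and all large $m$.

*Proof.* Put $m=20k^3$ and $\ell=\lceil200\ln(2m)\rceil$. For large $k$ we have $\ell\le500\log k$. Choose maps $\pi_1,\dots,\pi_\ell:[m]\to P$ and $\chi:\mathcal C^\ell\to\{0,1\}$ independently and uniformly at random. Colour $x\in\mathbb Z^m$ by
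$$\chi\big(\Phi((\pi_1)_*x),\dots,\Phi((\pi_\ell)_*x)\big).$$

Take any corner $(y+de_i)_{i\in[m]}$ with $1\le|d|\le N$. By (1), there are patterns $f_1,\dots,f_\ell$ of $\Phi$ such that the colour of $y+de_i$ is $\chi(v_i)$, where
$$v_i=\big(f_1(\pi_1(i)),\dots,f_\ell(\pi_\ell(i))\big).$$
It therefore suffices to show that, with positive probability, no $\ell$-tuple of patterns gives $\chi(v_1)=\dots=\chi(v_m)$.

Fix an $\ell$-tuple of patterns. The vectors $v_1,\dots,v_m$ are independent. By Lemma 10(b), each takes any given value with probability at most $(199/200)^\ell\le1/(2m)$.

Reveal $v_1,\chi(v_1),v_2,\chi(v_2),\dots$ in this order. For $i\ge2$, whatever has been revealed so far, $v_i$ differs from all earlier vectors with conditional probability at least $\frac12$. In that case $\chi(v_i)$ is a fresh uniform bit. Hence
$$\Pr\big(\chi(v_1)=\dots=\chi(v_m)\big)\le(3/4)^{m-1}.$$

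By Lemma 10(a), there are at most $2^{5k^3}$ $\ell$-tuples of patterns. Since $2^{5k^3}(3/4)^{20k^3-1}<1$, some choice of the maps gives an $N$-free colouring.

Finally, (3) gives $\log\log N=\log(L^h-1)=\Omega(k^2/\log k)$. For general large $m$, take $k=\lfloor(m/20)^{1/3}\rfloor$ and use the monotonicity of $G$. ∎

## 7. Conclusion

*Proof of Theorems 1 and 3.* Combine Propositions 8 and 11 with the inequalities $\mathrm{HJ}(m,r)>G(m,r)$ and $\mathcal I(m,r)>G(\lfloor m/2\rfloor,r)$ from Lemma 5. The fixed-alphabet statement of Theorem 3 was proved in Section 3. ∎

*Proof of Corollary 4.* The map $x\mapsto(x,-\sum_ix_i)$ sends $\{x,x+de_1,\dots,x+de_{m-1}\}$ to a corner in $\mathbb Z^m$ with difference $d$. Pull back the colouring of Proposition 6 to $[N]^{m-1}$ and take a largest colour class. This proves part 1. Part 2 follows in the same way, using letter counts.

For Exactly-$N$, put $d=N-\sum_iy_i$, so that $|d|\le mN$. Player $i$ knows the point $y+de_i$, since its $i$th coordinate is $N-\sum_{j\ne i}y_j$. Fix an $(mN)$-free $r$-colouring of $\mathbb Z^m$. Player 1 announces the colour of their point, and each other player says whether their own point has that colour. They all agree exactly when $d=0$. The cost is $\lceil\log r\rceil+m-1$ bits. Proposition 6 now gives part 3, and Proposition 8 gives the final statement. ∎

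We obtain the bound $2^{2^{cm}}$ with $2^m$ colours, but not with two. The loss comes from the number of patterns in Lemma 10(a), and we leave open whether $\mathrm{HJ}(m,2)\ge2^{2^{cm}}$. Our colourings use many independent directions, so they give no new bounds for arithmetic progressions.

## References

1. A. Ada, A. Chattopadhyay, O. Fawzi and P. Nguyen, The NOF multiparty communication complexity of composed functions, *Comput. Complexity* 24 (2015).
2. F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, *Proc. Nat. Acad. Sci. USA* 32 (1946).
3. E. R. Berlekamp, A construction for partitions which avoid long arithmetic progressions, *Canad. Math. Bull.* 11 (1968).
4. M. Campos, J. Fox and C. Schildkraut, A new lower bound for two-color van der Waerden numbers, arXiv:2608.20824.
5. A. K. Chandra, M. L. Furst and R. J. Lipton, Multi-party protocols, *Proc. STOC* (1983).
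6. D. Conlon and N. Kamčev, Intervals in the Hales–Jewett theorem, arXiv:1801.08919.
7. J. Fox and Z. Hunter, Three-color van der Waerden numbers grow super-exponentially, arXiv:2606.02541.
8. B. Green, Lower bounds for corner-free sets, *New Zealand J. Math.* 51 (2021).
9. V. Grolmusz, The BNS lower bound for multi-party protocols is nearly optimal, *Inform. and Comput.* 112 (1994).
10. A. W. Hales and R. I. Jewett, Regularity and positional games, *Trans. Amer. Math. Soc.* 106 (1963).
11. L. Hambardzumyan, T. Pitassi, S. Sherif, M. Shirley and A. Shraibman, An improved protocol for ExactlyN with more than 3 players, arXiv:2309.06554.
12. N. Kamčev and C. Spiegel, Another note on intervals in the Hales–Jewett theorem, arXiv:1811.04628.
13. I. Leader and E. Räty, A note on intervals in the Hales–Jewett theorem, arXiv:1802.03087.
14. N. Linial, T. Pitassi and A. Shraibman, On the communication complexity of high-dimensional permutations, arXiv:1706.02207.
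15. N. Linial and A. Shraibman, Larger corner-free sets from better NOF Exactly-$N$ protocols, arXiv:2102.00421.
16. Y. Mouhib, More lower bounds for Hales–Jewett and van der Waerden numbers, arXiv:2611.22205.
17. OpenAI, Quantitative superexponential bounds for van der Waerden numbers, preprint (September 2026), github.com/openai/math.
18. D. H. J. Polymath, Density Hales–Jewett and Moser numbers, arXiv:1002.0374.
19. R. A. Rankin, Sets of integers containing not more than a given number of terms in arithmetical progression, *Proc. Roy. Soc. Edinburgh Sect. A* 65 (1961).
20. S. Shelah, Primitive recursive bounds for van der Waerden numbers, *J. Amer. Math. Soc.* 1 (1988).
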